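# Strong convergence of Śniady's matrix models: a sharp criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Śniady constructed Gaussian random matrices whose mixed moments converge to those of $q$-Gaussian variables. For permutation-invariant weights, we give a necessary and sufficient condition for the operator norms of all polynomials to converge as well. Both of his examples satisfy it for every $0<q<1$, with doubly exponential tails and very large matrix coefficients. The same holds for independent double-scaled SYK Hamiltonians. Along the way we prove that the Fock representation of the $q$-commutation relations is faithful for all $|q|<1$.

## 1. Introduction

Fix $d\ge2$. For $A\subseteq[N]$, let $R^A$ be independent GUE matrices on the factors $A$ of $(\mathbb C^d)^{\otimes N}$, extended by the identity on the other factors. They are normalized by $\mathbb E\operatorname{tr}(R^A)^2=1$, where $\operatorname{tr}$ is the normalized trace. For a probability measure $\rho=\rho_N$ on the subsets of $[N]$, Śniady's matrix is
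$$S=\sum_A\sqrt{\rho(A)}\,R^A .$$
Let $S_1,\dots,S_r$ be independent copies. Other covariances are obtained by a linear change of variables. We call $\rho$ *exchangeable* if $\rho(A)$ depends only on $|A|$.

The $q$-Gaussian variables are $G_\mu=\ell_\mu+\ell_\mu^*$, with vacuum state $\tau$, where $\ell_1,\dots,\ell_r$ is the Fock representation of
$$L_\mu^*L_\nu-qL_\nu L_\mu^*=\delta_{\mu\nu}.\tag{1.1}$$
*Strong convergence* means that $\operatorname{tr}P(S)\to\tau(P(G))$ and $\|P(S)\|\to\|P(G)\|$ for every noncommutative polynomial $P$ in $r$ variables.

### Previous results

Śniady's main theorem [S] gives $\mathbb E\operatorname{tr}P(S)\to\tau(P(G))$ under hypotheses on the intersections of $\rho$-random sets. For exchangeable weights and $q<1$, these hypotheses force (see Section 6)
$$|A|/\sqrt N\to c\in(0,\infty)\ \text{ in $\rho_N$-probability},\qquad q=e^{-(1-d^{-2})c^2}.\tag{H}$$
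His two examples are the Bernoulli set of density $c/\sqrt N$ and the uniform set of size $\lfloor c\sqrt N\rfloor$.

Strongly convergent models have since been constructed by other means. Caspers and Chen [CC] did this for $|q|<\sqrt2-1$, allowing matrix coefficients larger than the random matrices. Davis [D] constructed Gaussian models for all $|q|<1$, and for mixed parameters, along suitable sequences of dimensions. The existence of strong models is therefore known.

For double-scaled SYK and spin glass Hamiltonians, the moment limits are in [ES, FTW, PS]. He [H], building on Basu, Kothari and Midha [BKM], found the spectral edge of a single SYK Hamiltonian of even order. Bandeira et al. [BK+] proved strong convergence to a $q$-Gaussian for a single directed Kikuchi matrix, in an iterated limit.

To my knowledge, joint strong convergence was not known for Śniady's models, for SYK, or for quantum spin glasses.

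### New results

Put $\rho_j=\rho(2^j\le|A|<2^{j+1})$ for $j\ge0$.

**Theorem A.** *Let $\rho_N$ be exchangeable and satisfy (H). The following are equivalent.*

1. *For every $r$, the tuple $(S_1,\dots,S_r)$ converges strongly in probability to $(G_1,\dots,G_r)$.*
2. *$\|S\|\to2/\sqrt{1-q}$ in probability.*
3. *$\displaystyle\mathcal E_N:=\sqrt N\sum_{j\ge0:\ 2^j\le c\sqrt N/4}2^{-j}\sqrt{\rho_j}\to0$.*

For example, in either of Śniady's models, move mass $t_N\to0$ to sets of size $k_N$, where $1\le k_N=o(\sqrt N)$. His hypotheses still hold, but strong convergence holds exactly when $t_N=o(k_N^2/N)$.

The next theorem concerns three models. In (b) and (c), $k/\sqrt N\to c>0$.

* **(a)** Śniady's model with exchangeable weights such that, for every $\varepsilon>0$, there is $b>0$ with $\rho_N(\,||A|/\sqrt N-c|>\varepsilon)\le e^{-b\sqrt N}$ for large $N$. This includes both of his examples.
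* **(b)** The SYK model $S=\binom Nk^{-1/2}\sum_{|A|=k}g_A\psi_A$. Here $N$ is even, the $\psi_A$ are the Hermitian Majorana monomials, and the $g_A$ are independent standard Gaussians. The parity of $k$ is fixed, and $q=(-1)^ke^{-2c^2}$.
* **(c)** The quantum spin glass, which is the analogous normalized Gaussian sum of all Pauli strings of weight $k$ on $N$ qubits. Here $q=e^{-4c^2/3}$.

**Theorem B.** *In each of these models, given $r,m,\varepsilon$, there are $a>0$ and $N_0$ such that*
$$\mathbb P\big(\|P(S)\|>(1+\varepsilon)\|P(G)\|\big)\le D\exp\big(-e^{a\sqrt N}\big)\tag{1.2}$$
*for all $N\ge N_0$, all $D$, and all $P$ of degree at most $m$ with coefficients in $M_D(\mathbb C)$.*

*Strong convergence holds almost surely. Moreover, $\|P_N(S)\|/\|P_N(G)\|\to1$ almost surely for any deterministic nonzero $P_N$ of bounded degree with coefficient dimensions $D_N\le\exp(e^{o(\sqrt N)})$.*

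Thus $D_N$ may exceed every power of the matrix size. In (a), the tail (1.2) is optimal up to the value of $a$, since $\operatorname{tr}S$ is Gaussian with variance $\sum_A\rho(A)d^{-2|A|}\ge e^{-C\sqrt N}$.

The two remaining theorems are ingredients of independent interest.

**Theorem C.** *For every $N$ and every exchangeable $\rho$, with constants depending only on $d$,*
$$\mathbb E\|S\|\asymp1+\sqrt N\sum_{j\ge0}2^{-j}\sqrt{\rho_j}.$$

For a single interaction order $k$, the scale $\sqrt N/k$ was known for SYK [BKM], and as a lower bound for spin models [BCD].

**Theorem D.** *Let $|q|<1$. If bounded operators $L_1,\dots,L_r$ satisfy (1.1), then $\|Q(L)\|\le\|Q(\ell)\|$ for every $\ast$-polynomial $Q$. Equivalently, the Fock representation of the universal $C^\ast$-algebra of (1.1) is faithful.*

Jørgensen, Schmitt and Werner [JSW] proved this for $|q|<\sqrt2-1$. Kuzmin [K] identified the image of the Fock representation for all $|q|<1$, leaving faithfulness open.

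### Method

Following [BKM], we realize the Gaussian moments on a bosonic Fock space. Following [CC], we deduce norm bounds from an approximate form of (1.1). Section 2 makes this deduction possible for all $|q|<1$.

Detecting the norm requires $n\gg N$ particles, where the obvious bound on the error in (1.1) contains the term $n/\sqrt N$. Section 3 proves an exclusion principle that replaces this term by $(\log n)/\sqrt N$.

We use standard Gaussian tools from [LT]: concentration, equivalence of moments, Sudakov minoration and the contraction principle.

## 2. The $q$-relations control all norms

For a word $u$ in the letters $1,\dots,r$, write $L_u=L_{u_1}\cdots L_{u_k}$, and let $u_I$ be the subword in positions $I$. Let $H_k$ be $(\mathbb C^r)^{\otimes k}$ with the inner product
$$\langle e_u,e_v\rangle_q=\sum_{\sigma\in\mathfrak S_k}q^{\operatorname{inv}\sigma}\,1[u=v\circ\sigma].$$
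On $\bigoplus_kH_k$ we have $\ell_\mu e_u=e_{\mu u}$. Put $\iota(I)=\#\{a<b:a\notin I,\ b\in I\}$. We use three known facts.

* **(F1)** [B2] Concatenation $M_{i,j}:H_i\otimes H_j\to H_{i+j}$ satisfies $\|M_{i,j}\|^2\le C_q:=\prod_{l\ge1}(1-|q|^l)^{-1}$. Its adjoint is $M_{i,j}^*e_u=\sum_{|I|=i}q^{\iota(I)}e_{u_I}\otimes e_{u_{I^c}}$.
* **(F2)** [B1] There is $\kappa_q>0$ such that $\|\xi\|_q^2\ge\kappa_q^k\|\xi\|_0^2$ on $H_k$, where $\|\cdot\|_0$ is the usual norm.
* **(F3)** The state $\tau$ is a faithful trace on $C^*(G)$, and $G_1$ has spectrum $[-2/\sqrt{1-q},2/\sqrt{1-q}]$ [BKS]. The algebra $C^*(G)$ is exact [KN].

For operators $L_\mu$ on a Hilbert space $\mathcal K$, define $\Lambda_k:H_k\otimes\mathcal K\to\mathcal K$ by $\Lambda_k(e_u\otimes h)=L_uh$.

**Lemma 2.1.** *If (1.1) holds and $\|L_\mu\|^2\le\beta$, then for every $k$*
$$\|\Lambda_k\|^2\le B_1:=C_q\sum_{j\ge0}|q|^{j^2}(r\beta/\kappa_q)^j<\infty .$$

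*Proof.* The relations give $L_\mu^*L_v=\sum_bq^{b-1}\delta_{\mu v_b}L_{v\setminus b}+q^{|v|}L_vL_\mu^*$, where $v\setminus b$ omits the $b$th letter. For $|u|=|v|=k$, apply this with $\mu=u_1,\dots,u_k$ in turn.

A resulting term is specified by sets $I,J\subseteq[k]$ of contracted positions, of size $k-j$, and a bijection $\sigma:I\to J$. The uncontracted annihilators contribute $j^2+\iota(I)$ to the exponent of $q$. The contracted ones contribute $\iota(J)+\operatorname{inv}\sigma$. Hence
$$L_u^*L_v=\sum_jq^{j^2}\sum_{|I|=|J|=k-j}q^{\iota(I)+\iota(J)}\langle e_{u_I},e_{v_J}\rangle_q\,L_{v_{J^c}}L_{u_{I^c}}^*.\tag{2.1}$$
Define $\Theta_j$ on $H_j\otimes\mathcal K$ by $\langle e_u\otimes h,\Theta_j(e_v\otimes h')\rangle=\langle h,L_vL_u^*h'\rangle$. Cauchy–Schwarz and (F2) give $\|\Theta_j\|\le(r\beta/\kappa_q)^j$. By (F1), identity (2.1) says that
$$\Lambda_k^*\Lambda_k=\sum_jq^{j^2}(M_{k-j,j}\otimes1)(1\otimes\Theta_j)(M_{k-j,j}^*\otimes1).$$
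Taking norms proves the lemma. ∎

Consider a normally ordered polynomial $Q(L)=\sum_{|u|,|v|\le m}a_{uv}\otimes L_uL_v^*$ with matrix coefficients. Put
$$a_{kl}=\sum_{|u|=k,\,|v|=l}a_{uv}\otimes|e_u\rangle\langle e_v|,$$
where the rank-one operators act from $H_l$ to $H_k$. Then
$$Q(L)=\sum_{k,l\le m}\Lambda_k(a_{kl}\otimes1)\Lambda_l^*.\tag{2.2}$$

**Lemma 2.2.** *We have $\|a_{kl}\|\le B_2\|Q(\ell)\|$, where $B_2=C_q\sum_{j\ge0}|q|^{\binom j2}$.*

*Proof.* For a family of maps $b_j:H_j\to H_j$, define
$$(a*b)_{kl}=\sum_jM_{k-j,j}(a_{k-j,l-j}\otimes b_j)M_{l-j,j}^*.$$
This product is associative because concatenation is. The blocks $H_l\to H_k$ of $Q(\ell)$ are $(a*\mathrm{id})_{kl}$.

Let $\mathsf s_j$ be $(-1)^jq^{\binom j2}$ times word reversal. This is the antipode of the braided tensor algebra. Reversal is unitary on $H_j$. For $|u|=k\ge1$,
$$(\mathrm{id}*\mathsf s)e_u=\sum_{I\subseteq[k]}(-1)^{|I^c|}q^{\iota(I)+\binom{|I^c|}2}e_{u_I\,\mathrm{rev}(u_{I^c})}=0.$$
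Indeed, toggling whether $k\in I$ preserves the word and the exponent, and changes the sign. So $\mathrm{id}*\mathsf s$ is the unit for $*$, and $a=(a*\mathrm{id})*\mathsf s$. Now apply (F1). ∎

**Proof of Theorem D.** Normal ordering does not increase the degree. By (2.2) and the two lemmas,
$$\|Q(L)\|\le B_1B_2(m+1)^2\|Q(\ell)\|\qquad\text{whenever }\deg Q\le m.$$
As usual with inequalities of Haagerup type, apply this to $(Q^*Q)^p$, take $2p$-th roots, and let $p\to\infty$. ∎

We need a stable version. Write $\Delta_{\mu\nu}=L_\mu^*L_\nu-qL_\nu L_\mu^*-\delta_{\mu\nu}$.

**Proposition 2.3.** *Given $q,r,m,\varepsilon$, there are $\eta>0$ and $m_0$ with the following property. Let $L_\mu$ be bounded operators on $\mathcal K_0\oplus\dots\oplus\mathcal K_n$ that map $\mathcal K_j$ to $\mathcal K_{j+1}$ and vanish on $\mathcal K_n$. Suppose $\|\Delta_{\mu\nu}|_{\mathcal K_j}\|\le\eta$ for $j<n$. Then*
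$$\|P(L+L^*)h\|\le(1+\varepsilon)\|P(G)\|\,\|h\|$$
*for all $D$, all $P$ of degree at most $m$ with coefficients in $M_D$, and all $h\in\mathbb C^D\otimes\mathcal K_{\le n-m_0}$.*

*Proof.* Take $\eta\le1$. Induction on $j$ gives $\|L_\mu\|^2\le\beta:=2/(1-|q|)$. Choose $p$ such that $m'=2pm$ satisfies $B_1B_2(m'+1)^2<(1+\varepsilon)^{2p}$.

Consider the identities (2.1) for $k\le m'$, and the normal orderings of the monomials in $L+L^*$ of degree at most $m'$. These are finitely many algebraic consequences of (1.1). For arbitrary operators, each holds up to a fixed linear combination of terms $x\Delta_{\mu\nu}y$, where $x,y$ are monomials. Hence, for some fixed $m_0$, each holds with error $O(\eta)$ on $\mathcal K'=\mathcal K_{\le n-m_0}$.

The proof of Lemma 2.1 now gives $\|\Lambda_k|_{H_k\otimes\mathcal K'}\|^2\le B_1+O(\eta)$ for $k\le m'$. Also, $\Lambda_k^*$ maps $\mathcal K'$ into $H_k\otimes\mathcal K'$.

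The monomials in $G$ are linearly independent, and bounded functionals are completely bounded. So, uniformly in $D$,
$$\text{each coefficient of a polynomial $Q$ of bounded degree has norm }O(\|Q(G)\|).\tag{2.3}$$
Together with (2.2) and Lemma 2.2, this gives, for $\deg Q\le m'$,
$$\|Q(L+L^*)|_{\mathbb C^D\otimes\mathcal K'}\|\le\big(B_1B_2(m'+1)^2+O(\eta)\big)\|Q(G)\|.$$
Take $Q=(P^*P)^p$ and $\eta$ small. For a unit vector $h$, Jensen's inequality gives $\|P(L+L^*)h\|^{2p}\le\langle h,Q(L+L^*)h\rangle$, which proves the claim. ∎

## 3. An exclusion principle

### Setting

Let $x\mapsto W_x$ be a projective unitary representation of a finite abelian group $\mathcal X$ on a finite-dimensional space $\mathcal V$. Then
$$W_y^*W_x=\omega(x,y)W_xW_y^*,$$
where $\omega$ is a bicharacter with $\omega(y,x)=\overline{\omega(x,y)}$. Let $w$ be a symmetric probability measure on $\mathcal X$. With independent standard complex Gaussians $g_x$, put
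$$S=\sum_x\sqrt{w(x)/2}\,(g_xW_x+\bar g_xW_x^*).\tag{3.1}$$
Its covariance is $\mathbb E\,S\otimes S=\sum_xw(x)W_x^*\otimes W_x$.

Every Śniady matrix has this form. Take $\mathcal X=(\mathbb Z_d^2)^N$, and let $W_x$ be tensor products of clock and shift matrices. To sample $x\sim w$, choose $A\sim\rho$ and then choose $x$ uniformly among the elements supported in $A$. The covariances agree because, on one site, $\sum_xW_x^*\otimes W_x$ equals $d$ times the flip.

Wick's formula gives
$$\mathbb E\,S^{2p}=\Big(\sum_\pi\mathbb E\prod_{e<f\text{ crossing}}\omega(x_e,x_f)\Big)\,1.\tag{3.2}$$
Here $\pi$ ranges over the pairings of $[2p]$, its chords are ordered by left endpoint, and the $x_e$ are independent with law $w$.

Let $\mathcal K_j$ be the space of symmetric $\mathcal V$-valued functions of $z_1,\dots,z_j$, where $z_i=(x_i,\mu_i)\in\operatorname{supp}w\times[r]$. Each variable carries $w$ times counting measure. Define $L_\mu(f):\mathcal K_j\to\mathcal K_{j+1}$ by
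$$(L_\mu(f)\psi)(z_1,\dots,z_{j+1})=\frac1{\sqrt{j+1}}\sum_i1[\mu_i=\mu]\,f(x_i)W_{x_i}\psi(z_1,\dots,\widehat{z_i},\dots,z_{j+1}).$$
Put $L_\mu=L_\mu(1)$. In terms of bosonic creation operators, $L_\mu=\sum_x\sqrt{w(x)}\,a_{x\mu}^*\otimes W_x$. By Wick's formula,
$$\mathbb E\,P(S)\text{ is the compression of }P(L+L^*)\text{ to }\mathcal K_0=\mathcal V.\tag{3.3}$$
We also have
$$\|L_\mu(f)|_{\mathcal K_j}\|\le\|f\|_\infty\|L_\mu|_{\mathcal K_j}\|.\tag{3.4}$$
For unimodular $f$, this follows by conjugating with multiplication by $\prod_if(x_i)$. The general case follows by convexity.

Identify operators $T$ on $L^2(w)$ with their kernels relative to $w$. On $L^2(w^j;\mathcal V)$, let $T^{[i]}$ act in the $i$th variable with kernel $T(x,y)W_xW_y^*$. This is the usual action in that variable, conjugated by multiplication by $W_{x_i}$. So $T\mapsto T^{[i]}$ is a unital $\ast$-homomorphism.

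Put $\Gamma_{\nu\mu}(T)=\sum_iT^{[i]}\otimes e_{\nu\mu}^{(i)}$, where the matrix unit acts on the variable $\mu_i$. Direct computation on $\mathcal K_j$ gives
$$L_\mu^*L_\nu=\delta_{\mu\nu}+\Gamma_{\nu\mu}(\omega),\qquad L_\nu(f)L_\mu(g)^*=\Gamma_{\nu\mu}(f\otimes\bar g).\tag{3.5}$$
In particular $\Delta_{\mu\nu}=\Gamma_{\nu\mu}(\omega-q)$, where $q$ denotes the constant kernel.

### Two lemmas

**Lemma 3.1.** *Let $T_1,\dots,T_j$ be positive contractions, with $j\le n$, and let $s\ge1$. Suppose that*
$$\|T_{i_1}\cdots T_{i_s}\|\le\big(s/(12n)\big)^{2s}\qquad\text{whenever }i_1<\dots<i_s.$$
*Then $\|\sum_iT_i\|\le2s$.*

*Proof.* We may assume $s\le n$. The polynomial
$$(1+zT_1)\cdots(1+zT_j)=\sum_kz^kE_k$$
has norm at most $1$ on the disc $|z+1|\le1$.

An ordered product of $k\ge s$ factors contains $\lfloor k/s\rfloor\ge k/(2s)$ consecutive blocks of length $s$. Hence $\|E_k\|\le(en/k)^k(s/(12n))^k\le4^{-k}$ for $k\ge s$. Since $|z|\le2$ on the disc, $\sum_{k\le s}z^kE_k$ has norm at most $2$ there.

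Bernstein's inequality, applied to matrix coefficients, bounds the derivative of this polynomial at $z=0$ by $2s$. That derivative is $\sum_iT_i$. ∎

Put $\hat w(z)=\sum_yw(y)\omega(z,y)$, which is real. For even $s$, define
$$\theta_s=\mathbb E\,\hat w(Z_s)^s,$$
where $Z_s$ is a sum of $s$ independent samples from $w$. Equivalently, $\theta_s=\mathbb E\,\omega(Z_s,Z_s')$ for an independent copy $Z_s'$.

**Lemma 3.2.** *If $|T(x,y)|\le B$, $s$ is even, and $i_1,\dots,i_s$ are distinct, then $\|T^{[i_1]}\cdots T^{[i_s]}\|\le B^s\theta_s^{1/4}$.*

*Proof.* We may take $i_l=l$ and ignore the other variables. The kernel of the product is
$$\prod_iT(x_i,y_i)\prod_{i<l}\omega(x_l,y_i)\cdot W_{x_1}\cdots W_{x_s}W_{y_1}^*\cdots W_{y_s}^*.$$
The two strings of $W$'s are unitary multiplication operators, so we can discard them.

Split $x=(x',x'')$ and $y=(y',y'')$ into halves, and let $\Sigma$ denote the sum of the entries. The remaining scalar kernel has the form
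$$\Phi(x',y')\,\Phi(x'',y'')\,\omega(\Sigma x'',\Sigma y'),\qquad|\Phi|\le B^{s/2}.$$
Let $K$ be the operator on $L^2(w^{s/2})$ with kernel $\omega(\Sigma x'',\Sigma y')$. Test the full kernel against functions $\phi,\psi$, with $x'$ and $y''$ held fixed. The result is at most $B^s\|K\|\,\|\phi(x',\cdot)\|_2\|\psi(\cdot,y'')\|_2$. Integrating over $x',y''$ bounds the norm by $B^s\|K\|$.

Finally, $KK^*$ has kernel $\hat w(\Sigma x-\Sigma\tilde x)^{s/2}$. Since $w$ is symmetric, $\|K\|^4\le\|KK^*\|_{HS}^2=\theta_s$. ∎

### A general criterion

For a kernel $F$, let $\|F\|_\wedge$ be the infimum of $\sum_\alpha\|f_\alpha\|_\infty\|g_\alpha\|_\infty$ over all decompositions $F=\sum_\alpha f_\alpha\otimes\bar g_\alpha$. The following theorem does not require exchangeability.

**Theorem 3.3.** *Given $|q|<1$ and $r,m,\varepsilon$, there is $\eta_0>0$ with the following property. Suppose that $\omega=q+F+E$ on $\operatorname{supp}w\times\operatorname{supp}w$, with Hermitian kernels $F$ and $E$. Suppose that an integer $n$ and an even $s\ge2$ satisfy*
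$$\theta_s\le(3n)^{-24s},\qquad\eta:=\|F\|_\wedge+s\|E\|+1/n\le\eta_0.$$
*Then $\|\Delta_{\mu\nu}|_{\mathcal K_j}\|\le2\eta/(1-|q|)$ for $j\le n$. Moreover, for every $P$ of degree at most $m$ with coefficients in $M_D$,*
$$\mathbb P\big(\|P(S)\|>(1+\varepsilon)\|P(G)\|\big)\le D\,(\dim\mathcal V)\,e^{-\eta_0n}.$$

*Proof.* Take $\eta_0\le(1-|q|)/2$. Then $|E(x,y)|\le3$.

Let $\Pi$ be the spectral projection of $|E|$ for $(n^{-2},\infty)$. Since $0\le\Pi\le n^4E^2$, the diagonal of its kernel is at most $9n^4$. By positivity, $|\Pi(x,y)|\le9n^4$ everywhere. Lemma 3.2 bounds a product of $s$ distinct $\Pi^{[i]}$ by
$$(9n^4)^s(3n)^{-6s}=(9n)^{-2s}\le\big(s/(12n)\big)^{2s}.$$
Lemma 3.1 now gives $\|\sum_{i\le j}\Pi^{[i]}\|\le2s$ for $j\le n$. Since $|E|\le\|E\|\Pi+n^{-2}\,\mathrm{id}$, Cauchy–Schwarz yields
$$\|\Gamma_{\nu\mu}(E)|_{\mathcal K_j}\|\le\Big\|\sum_{i\le j}|E|^{[i]}\Big\|\le2s\|E\|+1/n.$$

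Put $\beta_j=\max_\mu\|L_\mu|_{\mathcal K_j}\|^2$ and $\beta_{-1}=0$. By (3.4) and (3.5),
$$\|\Delta_{\mu\nu}|_{\mathcal K_j}\|\le\|F\|_\wedge\,\beta_{j-1}+2s\|E\|+1/n.$$
If $\beta_{j-1}\le2/(1-|q|)$, the right side is at most $2\eta/(1-|q|)\le1$. Then $\beta_j\le2+|q|\beta_{j-1}\le2/(1-|q|)$. The first assertion follows by induction.

Truncate the Fock space at level $n$. For small $\eta_0$, Proposition 2.3 applies to $P$ and $P^*$ with $\varepsilon/2$ in place of $\varepsilon$. Take $p=\lfloor(n-m_0)/(2m)\rfloor$. Applying the proposition $2p$ times and using (3.3), we get
$$\mathbb E\|P(S)\|^{2p}\le\mathbb E\operatorname{Tr}\big(P(S)^*P(S)\big)^p\le D\,(\dim\mathcal V)\big((1+\varepsilon/2)\|P(G)\|\big)^{2p}.$$
Markov's inequality finishes the proof, after decreasing $\eta_0$. ∎

## 4. Proof of Theorem B

**Step 0: truncation.** In model (a), write $S=\sqrt{1-t}\,S'+S''$, where $S'$ is the model conditioned on
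$$c\sqrt N/2\le|A|\le2c\sqrt N\tag{4.1}$$
and $t\le e^{-b\sqrt N}$. By (3.2), $\mathbb E\|S''\|^{2p}\le d^N(2pt)^p$. Taking $p=\lceil e^{b\sqrt N/2}\rceil$ gives $\mathbb P(\|S''\|>1/N)\le\exp(-e^{b\sqrt N/3})$ for large $N$. By (2.3), it suffices to prove the theorem for $S'$. We may thus assume (4.1) in all three models.

Each model has the form (3.1) with $\mathcal X=\mathcal X_0^N$. A sample from $w$ has independent labels of law $\chi$ on an exchangeable set $A$, and is zero elsewhere. On $\operatorname{supp}w$ we have $\omega(x,y)=\varsigma\prod_i\omega_0(x_i,y_i)$ for a sign $\varsigma$. The number $\zeta=\sum_b\chi(b)\omega_0(a,b)$ is the same for all $a\ne0$.

| Model | $\mathcal X_0$ | $\chi$ | $\varsigma$ | $\zeta$ |
|---|---|---|---|---|
| (a) | $\mathbb Z_d^2$ | uniform | $1$ | $0$ |
| (b) | $\mathbb Z_2$ | point mass at $1$ | $(-1)^k$ | $-1$ |
| (c) | $\mathbb Z_2^2$ | uniform on nonzero elements | $1$ | $-1/3$ |

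In (b), $\omega_0(a,b)=(-1)^{ab}$. In every case $\alpha:=1-\chi(0)\ge3/4$ and $q=\varsigma e^{-c^2\alpha(1-\zeta)}$.

**Step 1: decay of $\theta_s$.** We show that, for large $N$,
$$\theta_s\le2e^{-c^2s^2/80}\qquad\text{for even }s\le\sqrt N/(32c).\tag{4.2}$$
Write $|z|$ for the size of the support of $z$. We have $|\hat w(z)|=|\mathbb E\zeta^H|$, where $H=|A\cap\operatorname{supp}z|$. Given $|A|$, the variable $H$ is hypergeometric, hence distributed as a sum of independent Bernoulli variables [VM]. Since $|1-p+p\zeta|^2\le1-2p(1-p)$, conditionally $|\mathbb E\zeta^H|\le e^{-\operatorname{Var}H}$. For $|z|\le N/2$ we have $\operatorname{Var}H\ge|A||z|/(4N)$, and therefore
$$|\hat w(z)|\le e^{-c|z|/(8\sqrt N)}.$$

Now condition on the sizes of the $s$ sets used to form $Z_s$. Their total $h$ lies between $cs\sqrt N/2$ and $N/16$. Reveal the $h$ sites and their labels one at a time. At each step, with conditional probability at least $\frac{15}{16}\cdot\frac34>\frac23$, the site is new and the label is nonzero. Such a step increases the support size of the partial sum by one. Any other step decreases it by at most one.

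By the Azuma–Hoeffding inequality, $|Z_s|\ge h/5$ except with probability $e^{-h/200}$. Hence $\theta_s\le e^{-cs\sqrt N/400}+e^{-c^2s^2/80}$, which gives (4.2).

**Step 2: decomposition of $\omega$.** We show that for each $\gamma>0$ and all large $N$,
$$\omega=q+F+E,\qquad\|F\|_\wedge\le\gamma,\qquad\|E\|\le2/\sqrt N,\tag{4.3}$$
with $F,E$ Hermitian.

Let $\omega_{\rm av}(x,y)$ be the average of $\omega(\sigma x,y)$ over $\sigma\in\mathfrak S_N$. We use the multiplicity argument of Sarnak and Xue [SX]. The operator $\omega$ commutes with $\mathfrak S_N$ and has Hilbert–Schmidt norm $1$. The operator $\omega-\omega_{\rm av}$ is its part on the orthogonal complement of the invariant functions.

For large $N$, every $x$ is fixed by a transposition, so the sign representation does not occur in $L^2(w)$. All other nontrivial irreducible representations have dimension at least $N-1$. Thus
$$\|\omega-\omega_{\rm av}\|\le(N-1)^{-1/2}.$$

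Expanding $\prod_i(1+(\omega_0(x_i,y_i)-1))$ and averaging gives
$$\omega_{\rm av}(x,y)=\varsigma\sum_{j\ge0}\frac1{j!}\sum_{\mathbf a,\mathbf b\in(\mathcal X_0\setminus0)^j}f_{\mathbf a}(x)f_{\mathbf b}(y)\prod_{l\le j}\big(\omega_0(a_l,b_l)-1\big).$$
Here $f_{\mathbf a}(x)$ is the number of tuples of distinct sites carrying the labels $\mathbf a$, divided by $\sqrt{N(N-1)\cdots(N-j+1)}$. It is zero for $j>N$. By (4.1), $0\le f_{\mathbf a}\le(4c)^j$.

Let $\mathcal G_\delta$ be the set of $x\in\operatorname{supp}w$ in which each label $a\ne0$ occurs between $(c\chi(a)-\delta)\sqrt N$ and $(c\chi(a)+\delta)\sqrt N$ times. On this set,
$$f_{\mathbf a}=c^j\prod_l\chi(a_l)+O_j(\delta+N^{-1/2}).$$
Substituting these constants into the series gives exactly $q$. By dominated convergence in $j$, the kernel $F=(\omega_{\rm av}-q)1_{\mathcal G_\delta\times\mathcal G_\delta}$ satisfies $\|F\|_\wedge\le\gamma$ for small fixed $\delta$ and large $N$.

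The hypothesis on $|A|$ and Hoeffding's inequality give $w(\mathcal G_\delta^c)\le e^{-b'\sqrt N}$ for some $b'>0$. Hence $\|\omega_{\rm av}-q-F\|_{HS}=o(N^{-1/2})$. This proves (4.3).

**Step 3: the upper bound.** Take $\gamma=\eta_0/3$. Let $s$ be the largest even integer not exceeding $\min(\eta_0/6,1/(32c))\sqrt N$, and let $n=\lceil e^{2a\sqrt N}\rceil$. For small $a>0$ and large $N$, (4.2) and (4.3) verify the hypotheses of Theorem 3.3. Since $\dim\mathcal V=e^{O(N)}$, we obtain (1.2). Borel–Cantelli gives the almost sure upper bounds.

**Step 4: traces.** In Step 3, $\eta_0$ may be taken arbitrarily small. Hence $\Delta_{\mu\nu}\to0$ in norm on each fixed level. Normal ordering and (3.3) give $\mathbb E\operatorname{tr}P(S)\to\tau(P(G))$.

The $W_x$ are orthonormal for $\operatorname{tr}$, so the linear map $g\mapsto S$ into $L^2(\operatorname{tr})$ has squared norm at most $2\max_xw(x)$. The Gaussian Poincaré inequality and boundedness of the moments give
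$$\operatorname{Var}\operatorname{tr}P(S)=O\big(\max_xw(x)\big)=O\big(2^{-c\sqrt N/2}\big).$$
This is summable, so the traces converge almost surely.

**Step 5: the lower bound.** Work on the almost sure event that all traces converge and the $\|S_\mu\|$ are bounded. For a fixed coefficient dimension $k$, faithfulness of $\tau$ gives $\liminf\|P(S)\|\ge\|P(G)\|$. By compactness, this is uniform over $P$ of degree at most $m$ with $\|P(G)\|=1$.

Let $\mathcal P$ be the span of the monomials in $G$ of degree at most $m$. Exactness provides [P, Ch. 17] an integer $k$ and a linear map $v:\mathcal P\to M_k$ such that, for all $D$,
$$\|P(G)\|\le\|(\mathrm{id}\otimes v)P(G)\|\le(1+\varepsilon)\|P(G)\|.$$
Vectors in $\mathbb C^D\otimes\mathbb C^k$ have Schmidt rank at most $k$. So there are contractions $V_1,V_2:\mathbb C^k\to\mathbb C^D$ such that replacing $P$ by $P'=V_1^*PV_2$ leaves the middle norm unchanged. For large $N$, independently of $D$ and $P$,
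$$\|P(S)\|\ge\|P'(S)\|\ge(1-\varepsilon)\|P'(G)\|\ge\frac{1-\varepsilon}{1+\varepsilon}\|P(G)\|.$$
This completes the proof of Theorem B. ∎

## 5. Proof of Theorem C

### Wick weights

In (3.2), condition on the sets $A_e$ used to sample the $x_e$, and call the resulting term $\operatorname{wt}(\pi,(A_e))$. Let $J$ be the antisymmetric matrix with $J_{ef}=1$ if $e<f$ cross, and $J_{ef}=0$ if $e,f$ do not cross.

A site $i$, with $I=\{e:i\in A_e\}$, contributes the factor
$$\mathbb E_{a,b\in\mathbb Z_d^I}\,e^{2\pi\mathrm i\,a^TJ_Ib/d}=|J_I\mathbb Z_d^I|^{-1},$$
where $J_I$ is the principal submatrix. The size of this image increases with $I$. It is at most $d$ raised to the number of nonzero rows of $J_I$. Hence $\operatorname{wt}$ is nonincreasing in each $A_e$, and
$$1\ge\operatorname{wt}(\pi,(A_e))\ge\prod_{e<f\text{ crossing}}d^{-2|A_e\cap A_f|}.\tag{5.1}$$

### Upper bound

**Lemma 5.1.** *There are absolute constants $C$ and $K_0\ge4$ with the following property. If $A$ contains each site independently with probability $p$, where $K_0/N\le p\le1/(2\sqrt N)$, then $\mathbb E\operatorname{tr}S^{2N}\le\big(C/(p\sqrt N)\big)^{2N}$.*

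*Proof.* The assumptions imply $p\le1/16$. Here $w=w_0^{\otimes N}$, with $w_0=(1-p)\delta_0+p\,\mathrm{Unif}(\mathbb Z_d^2)$. Let $\Pi_0$ be the projection onto the constants in $L^2(w_0)$, and put $\alpha=1-d^{-2}$.

We have $(\omega_01)(a)=1-p\,1[a\ne0]$. Also, $\omega_0(a,b)=1$ unless both $a$ and $b$ are nonzero. Therefore
$$\langle1,\omega_01\rangle=1-\alpha p^2,\qquad\|\Pi_0^\perp\omega_0\Pi_0\|\le p^{3/2},\qquad\|\Pi_0^\perp\omega_0\Pi_0^\perp\|\le2p.$$
Using $2p^{3/2}uv\le p^2u^2/4+4pv^2$, we obtain
$$\pm\omega_0\le(1-p^2/2)(\Pi_0+7p\,\Pi_0^\perp).$$
Such a two-sided inequality passes to tensor powers. Put $U_t=(\Pi_0+t\Pi_0^\perp)^{\otimes N}$ and $\lambda=(1-p^2/2)^N$. Then
$$\omega\le\lambda U_{7p}\le\lambda U_0+14p\,U_{1/2}.$$
The kernel of $U_0$ is $1$, so (3.5) with $r=1$ gives
$$L^*L\le1+\lambda LL^*+14p\sum_iU_{1/2}^{[i]}.\tag{5.2}$$

Take $t=\lceil1/p\rceil$ and $s=4t\le5/p$. A product of $s$ distinct $U_{1/2}^{[i]}$ is the $N$th tensor power of the one-site operator
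$$\prod_{i\le s}\tfrac12\big(1+\Pi_0^{[i]}\big)=2^{-s}\sum_{I\subseteq[s]}\prod_{i\in I}\Pi_0^{[i]}.$$
For one site, $\theta_{2t}=1-\alpha(1-(1-p)^{2t})^2\le1/2$. At least half of the sets $I$ have size at least $2t$. By Lemma 3.2, the one-site operator has norm at most $(1+2^{-1/4})/2\le e^{-1/13}$.

For $K_0$ large enough, the full product therefore has norm at most
$$e^{-N/13}\le e^{-Nps/65}\le(3Np)^{-2s}\le\big(s/(12N)\big)^{2s}.$$
By Lemma 3.1, the last term of (5.2) is at most $140$ on the levels $j\le N$. Induction gives $\|L|_{\mathcal K_j}\|^2\le141/(1-\lambda)\le564/(Np^2)$ on these levels. Now use (3.3). ∎

Suppose $\rho$ is exchangeable and supported on $|A|\ge k$, where $1\le k\le\sqrt N$. We claim that
$$\mathbb E\|S\|\le C\sqrt{dN}/k.\tag{5.3}$$
Since $\|S\|^{2N}\le d^N\operatorname{tr}S^{2N}$, it suffices to bound this moment. If $k<2K_0$, use $\mathbb E\operatorname{tr}S^{2N}\le(2N)^N$.

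Otherwise, let $B$ be a Bernoulli set with $p=k/(2N)$. Then $\mathbb P(|B|\le k)\ge1/2$. Conditioned on this event, $B$ can be coupled so that $B\subseteq A$. By positivity and monotonicity of the Wick weights, $\mathbb E\operatorname{tr}S^{2N}$ is at most $2^N$ times the Bernoulli moment. Lemma 5.1 gives (5.3).

For general $\rho$, let $S^{(j)}$ be the part of $S$ with $2^j\le|A|<2^{j+1}$. After normalizing, apply (5.3) to each $S^{(j)}$ with $2^j\le\sqrt N$. Apply it with $k=\sqrt N$ to the sum of the remaining blocks. The empty set contributes at most $1$. The triangle inequality gives the upper bound in Theorem C.

### Lower bound

Put $a_j=2^{-j}\sqrt{N\rho_j}$. By Jensen's inequality, deleting independent centered summands cannot increase the expected norm.

*Large scales.* Since $\mathbb E\operatorname{tr}S^2=1$, equivalence of Gaussian moments gives $\mathbb E\|S\|\gtrsim1$. Also $\sum_{2^j>\sqrt N}a_j\le2$.

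*Bounded scales.* Choose at least $e^{N/8}$ binary words of length $N$ with mutual Hamming distances at least $N/4$. The corresponding diagonal entries of $S^{(j)}$ have mutual squared $L^2$-distances at least $\rho_jd^{-2^{j+1}}/2$. Sudakov minoration gives
$$\mathbb E\|S\|\gtrsim d^{-2^j}a_j.\tag{5.4}$$

*Intermediate scales.* Let $\mathcal J=\{j\ge j_0:2^j\le\sqrt N\}$, with $j_0$ to be chosen, and let $Y=\sum_{j\in\mathcal J}S^{(j)}$. Put $n_j=\lceil N4^{-j}\rceil\le2N4^{-j}$.

Expand $\mathbb E\operatorname{tr}Y^{2N}$ over colorings of $[2N]$ by $\mathcal J$ and over pairings that respect the colors. All terms are nonnegative. Suppose color $j$ occurs $2m_j$ times. Divide its positions, in order, into groups of $2n_j$, the last possibly shorter. Keep only the pairings that stay within these groups.

A group of $2b$ points has at least $b!\ge n_j^be^{-n_j}$ pairings. So the number of pairings kept is at least
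$$\prod_jn_j^{m_j}e^{-m_j-n_j}\ge e^{-4N}\prod_jn_j^{m_j}.$$
At most $n_l$ chords of color $l$ pass over any point. Hence a chord crosses at most $2n_l$ chords of color $l$. For chords $e,f$ of colors $j,l$, exchangeability gives $\mathbb E|A_e\cap A_f|\le2^{j+l+2}/N$. Charging each crossing to a chord of the smaller color, we get
$$\mathbb E\sum_{e<f\text{ crossing}}|A_e\cap A_f|\le\sum_jm_j\sum_{l\ge j}16\cdot2^{j-l}\le32N.$$
By (5.1) and Jensen's inequality, each pairing kept has expected weight at least $d^{-64N}$.

Use $\rho_jn_j\ge a_j^2$ and sum over the colorings. With independent random signs $\epsilon_j$, and since $|\mathcal J|\le N$,
$$\mathbb E\operatorname{tr}Y^{2N}\ge(e^4d^{64})^{-N}\,\mathbb E\Big(\sum_{\mathcal J}\epsilon_ja_j\Big)^{2N}\ge(2e^4d^{64})^{-N}\Big(\sum_{\mathcal J}a_j\Big)^{2N}.\tag{5.5}$$

For a unit vector $u$ with reduced density matrix $\varrho_A$,
$$\mathbb E\langle u,R^Au\rangle^2=d^{-|A|}\operatorname{Tr}\varrho_A^2\le d^{-|A|}.\tag{5.6}$$
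Gaussian concentration therefore gives
$$(\mathbb E\|Y\|^{2N})^{1/(2N)}\le\mathbb E\|Y\|+C\Big(N\sum_{\mathcal J}\rho_j2^{-2^j}\Big)^{1/2}\le\mathbb E\|Y\|+C\sum_{\mathcal J}2^{\,j-2^{j-1}}a_j.$$
For $j_0=j_0(d)$ large enough, comparison with (5.5) yields $\mathbb E\|S\|\ge\mathbb E\|Y\|\gtrsim_d\sum_{\mathcal J}a_j$. The scales $j<j_0$ are covered by (5.4). This proves Theorem C. ∎

## 6. Proof of Theorem A

Choose $\varepsilon_N\to0$ such that $t_N:=\rho(\,||A|/\sqrt N-c|>\varepsilon_N)\to0$. Then choose positive $u_N\to0$ with $\sqrt{t_N}/u_N\to0$. For large $N$, split $S=X+Y+Y'$ into independent parts:

* $X$ contains the sets with $||A|/\sqrt N-c|\le\varepsilon_N$;
* $Y$ is the sum of the blocks $S^{(j)}$ with $2^j\le u_N\sqrt N$;
* $Y'$ contains all other sets.

The matrix $X/\sqrt{1-t_N}$ is of type (a). By Theorem B, independent copies of $X$ converge strongly to $G$. Theorem C gives $\mathbb E\|Y'\|=O(\sqrt{t_N}/u_N)\to0$. The terms of $\mathcal E_N$ with $2^j>u_N\sqrt N$ sum to at most $2\sqrt{t_N}/u_N$. Applying Theorem C to $Y$, we conclude that
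$$\mathcal E_N\to0\iff\mathbb E\|Y\|\to0.$$
This proves (3)⇒(1). The implication (1)⇒(2) follows from (F3).

Now assume (2). By (5.6), $\operatorname{Var}\|S\|\le\sum_A\rho(A)d^{-|A|}\to0$. Hence $\|S\|$, and therefore also $\|X+Y\|$, converges to $\|G_1\|$ in $L^2$. In particular, $\mathbb E\|Y\|=O(1)$. We will show that the top eigenvalues of $X$ and $Y$ add.

Fix a real polynomial $f$ with $\tau(f(G_1)^2)=1$. Let $\psi$ be a unit top eigenvector of $Y$, chosen as a measurable function of $Y$, and put $\phi=f(X)\psi$. By (3.2), the expectation of any polynomial in $X$ is scalar. Independence gives
$$\mathbb E\|\phi\|^2\to1,\qquad\mathbb E\|\phi\|^4\le\mathbb E\operatorname{tr}f(X)^4=O(1),\qquad\mathbb E\langle\phi,X\phi\rangle\to\tau\big(G_1f(G_1)^2\big).$$
Consequently,
$$\limsup\mathbb E\langle\phi,(X+Y)\phi\rangle\le\|G_1\|.\tag{6.1}$$

Let $\Psi(B)=\mathbb E_X[f(X)Bf(X)]$. Wick's formula gives $\Psi(W_y)=m(y)W_y$, where $m(y)=\mathbb E\operatorname{tr}(W_y^*f(X)W_yf(X))$ is real and $m(0)\to1$.

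The expansions of $m(y)$ and $m(0)$ differ only by factors $\omega(x_e,y)^{\pm1}$. These equal $1$ unless the supports of $x_e$ and $y$ meet. Therefore
$$|m(y)-m(0)|=O(|y|/\sqrt N)=O(u_N)$$
uniformly over the $y$ occurring in $Y$. Apply the contraction principle to the independent symmetric summands in the expansion (3.1) of $Y$. It gives $\mathbb E\|\Psi(Y)-Y\|\le o(1)\,\mathbb E\|Y\|\to0$. Thus
$$\mathbb E\langle\phi,Y\phi\rangle=\mathbb E\langle\psi,\Psi(Y)\psi\rangle=\mathbb E\lambda_{\max}(Y)+o(1).$$
Substituting in (6.1), we obtain
$$\limsup\mathbb E\lambda_{\max}(Y)\le\|G_1\|-\tau\big(G_1f(G_1)^2\big).$$
By (F3), the right side can be made arbitrarily small by the choice of $f$.

Finally, $\|Y\|\le\lambda_{\max}(Y)+\lambda_{\max}(-Y)+|\operatorname{tr}Y|$. The law of $Y$ is symmetric, and $\mathbb E|\operatorname{tr}Y|\le\sqrt{t_N}$. So $\mathbb E\|Y\|\to0$, which is (3). ∎

**Why (H) covers the exchangeable case of Śniady's theorem.** His third hypothesis says that, for independent sets, the variables $|A_i\cap A_j|$ converge in law to independent, identically distributed finite variables. For exchangeable weights this makes $|A|/\sqrt N$ tight.

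Let $\xi$ be a subsequential limit of $|A|/\sqrt N$, and put $\varphi(u)=\mathbb Ee^{-u\xi}$. Asymptotic independence of the events $A_1\cap A_2=\emptyset$ and $A_1\cap A_3=\emptyset$ gives $\mathbb E\varphi(\xi)^2=(\mathbb E\varphi(\xi))^2$. The function $\varphi$ is strictly decreasing unless $\xi=0$, so $\xi$ is a constant $c$. This constant is determined by $\lim\mathbb P(A_1\cap A_2=\emptyset)=e^{-c^2}$. The intersections are then asymptotically Poisson with mean $c^2$, so his parameter is $q=e^{-(1-d^{-2})c^2}$. Thus $q<1$ gives (H).
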